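\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\prf}{\noindent{\bf Proof}\ }

\begin{document}
\title{Rayleigh scattering and radiative transfer\\ without weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive Rayleigh's attenuation law and the radiative transfer equation for long
waves in a lattice of independent random springs, in every dimension $d\ge2$ and
at any fixed contrast. As in the loop vertex expansion, the vertices are
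unexpanded resolvents of a renormalization group slice.
\end{abstract}

\section{Introduction}

A long wave hardly feels the disorder of the medium which carries it. If the
heterogeneities have unit size and the wave number is $\eps$, it should travel for
about $\eps^{-d}$ periods, hence over a distance $\eps^{-d-1}$, before it is
scattered. In three dimensions this is Rayleigh's fourth power law \cite{Ray},
which also governs the damping of sound by the defects of a crystal \cite{Kle}. On
that scale the energy should obey a linear Boltzmann equation, the equation of
radiative transfer \cite{RPK}. The small parameter in this picture is the
frequency. The medium is fixed and its contrast may be large.

Rigorous derivations of kinetic equations have used other small parameters. For the
Schr\"odinger equation the weak coupling limit is due to Spohn \cite{Sp} for short
kinetic times and to Erd\H os and Yau \cite{EY} for all of them. Diffusive times
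are reached in \cite{ESY,BDH}, and dilute scatterers are treated in \cite{EE}. For
lattice waves Lukkarinen and Spohn \cite{LS} obtained radiative transfer when the
variance of the random masses tends to zero. Long waves at fixed contrast are well
understood in one dimension and in layered media \cite{FGPS}, where one can use
transfer matrices.

In higher dimension fixed contrast is the domain of stochastic homogenization. That
theory replaces the medium by a homogeneous one with dispersive corrections, and
justifies the replacement for up to about $\eps^{-d/2}$ periods \cite{BG,DGR}. It
stops there because stationary correctors exist only below order $d/2$. The finer
descriptions of ensemble averages in \cite{Bou,KL,DLP} concern the static equation.
So the known results reach the square root of the number of periods at which
scattering begins. To our knowledge neither Rayleigh's law nor the transfer
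equation has been proved for a fixed medium in dimension $d\ge2$.

The obstacle is that two expansions would have to be controlled together. At short
distance all orders in the contrast contribute, and at long distance there are
factorially many collision graphs. We perform neither, in a way that resembles the
loop vertex expansion of Magnen and Rivasseau \cite{MR}. There the propagator of a whole
renormalization group slice, in the presence of a random ultralocal field, is kept
as a resolvent and bounded in norm, uniformly in the field. These resolvents become
the vertices. One extracts only the tree lines which connect them, and each such
line merely cuts a resolvent in two. The long distance behavior is then obtained
from one resolvent step, one integration by parts and a closed inequality.

In this paper we borrow the use of slice resolvents, with the spring constants as the ultralocal field.
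All scales below the wavelength are absorbed into a single vertex. It is not small,
but a tree line attached to it costs $\eps^d$ at any contrast, and one line at a
time turns out to be enough. We prove that the mean wave is damped at Rayleigh's
rate (Theorem \ref{rayleigh}) and that the mean phase space energy density solves
the transfer equation at all kinetic times (Theorem \ref{transfer}). The cross
section is explicit in terms of the correctors of the static problem, so it
contains all orders in the contrast.

Several other tools are borrowed. Combining Meyers' estimate with a variance
inequality goes back to Naddaf and Spencer \cite{NS}, see also \cite{CN}. The static
bounds of Section \ref{static} are variants of known ones \cite{GO,MaO}; we prove
them because our slices are nonlocal and complex. The use of Ward identities,
self-consistent equations and a bootstrap in the spectral parameter comes from
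random matrix theory \cite{EKYY,BK}. Closest to Sections \ref{mean} and
\ref{energy} is the work of Black, Drogin and Hern\'andez \cite{BDH} on the weakly
disordered Anderson model. From it we take the strategy of entering the kinetic
regime with an a priori $L^4$ bound on the resolvent, inherited from shorter times.

\section{The example of the static medium}\label{static}

Let $d\ge2$. The edge $e=(x_e,j)$ of $\Z^d$ joins $x_e$ to the next site in
direction $j$, and $\nabla f(e)$ is the increment of $f$ along $e$. Functions of
edges are also regarded as $\mathbb C^d$ valued functions of sites. The spring
constants $a_e=1+b_e$ are independent and identically distributed, not
deterministic, and $|b_e|\le\theta<1$. Up to the unit of time this covers every
nondegenerate law with compact support in $(0,\infty)$. The displacements obey
\[
\ddot{\mathsf y}=-H\mathsf y,\qquad H=\nabla^*a\nabla .
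\]
A bar denotes expectation, a star the adjoint or complex conjugate, and a
superscript $t$ the transpose. We write $\br{x}=1+|x|$. The letters $C$ and $c$
stand for positive constants which do not depend on the scales $L,\ell,\eps$
below. An exponent $N$ can always be taken arbitrarily large.

Let $a'$ be an independent copy of $a$ and $\E'$ the expectation over $a'$. Let
$a^e$ be $a$ with $a_e$ replaced by $a'_e$, and put $\Delta_eF=F(a^e)-F(a)$. Order
the edges lexicographically, let $\mathcal F_e$ be generated by the springs up to
and including $e$, and put $d_eF=-\E[\Delta_eF|\mathcal F_e]$. The $d_e$ are
mutually orthogonal projections with sum $1-\E$. Hence
\begin{equation}\label{line}
\E[FG]-\E F\,\E G=\sum_e\E[d_eF\,d_eG]=-\sum_e\E[d_eF\,\Delta_eG].
\end{equation}
This is our tree formula for two vertices. We also use the moment form of the
Efron--Stein inequality \cite[Theorem 2]{BBLM}. With $\|\cdot\|_p$ the $L^p$ norm in
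probability and $p\ge2$, it gives
\begin{equation}\label{ES}
\|F-\E F\|_p\le C_p\Big\|\Big(\sum_e|\Delta_eF|^2\Big)^{1/2}\Big\|_p .
\end{equation}

A convolution operator $K=K^t$ on edge functions is called a \emph{slice of range}
$L\ge2$ if
\begin{equation}\label{slice}
\theta\|K\|\le\theta_1:=\frac{1+\theta}2,\qquad
|\partial^\gamma\hat K(k)|\le C_\gamma(|k|+1/L)^{-|\gamma|}
\quad\text{for all }\gamma,\ k\in[-\pi,\pi]^d .
\end{equation}
Fix a smooth even $\chi$ with values in $[0,1]$, equal to $1$ for $|k|\le1$ and to
$0$ for $|k|\ge2$. Let $\chi_\ell$ be the multiplier $\chi(\ell k)$. If
$\Pi=\nabla(\nabla^*\nabla)^{-1}\nabla^*$ is the projection on gradients, then
$\Pi_\ell=(1-\chi_\ell)\Pi$ is a slice of range $\ell$. To a slice we associate
\[
R=(1+Kb)^{-1},\qquad T=bR,\qquad W=T-\bar T .
\]

By dyadic decomposition the second condition in (\ref{slice}) implies
$\sum_x|K(x)|\le C\log L$. By Mikhlin's theorem it also bounds $K$ on $\ell^4$,
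uniformly in $L$. Interpolation gives an $r>2$ with
$\theta\|K\|_{r\to r}\le(1+\theta_1)/2$. Therefore, \emph{for every configuration
of the springs},
\begin{equation}\label{norm}
\|R\|_{2\to2}+\|R\|_{r\to r}\le C .
\end{equation}
Since $[x_j,R]=-R[x_j,K]bR$, an $N$-fold commutator of $R$ with the coordinates has
norm at most $C_NL^N$. Thus
\begin{equation}\label{decay}
|R(e,e')|\le C_N\br{(x_e-x_{e'})/L}^{-N},\qquad
|\partial^\gamma\hat{\bar T}|\le C_\gamma L^{|\gamma|}.
\end{equation}
Finally a difference cuts a resolvent in two. With $1_e$ the projection on the
edge $e$,
\begin{equation}\label{cut}
\Delta_eR=(a_e-a'_e)R(a^e)K1_eR,\qquad
\Delta_eT=(a'_e-a_e)R(a^e)^t1_eR .
\end{equation}

On average the kernel of $R$ is almost summable.

\begin{theorem}\label{annealed}
For all $p$, $N$ and $\delta>0$, a slice of range $L$ satisfies
\[
\sum_{e'}\br{(x_e-x_{e'})/L}^N\|R(e,e')\|_p\le CL^\delta .
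\]
\end{theorem}

\prf By (\ref{decay}) it suffices to treat $N=0$. For a stationary kernel $S$ put
$[S]_p=\sum_j\sum_{e'}\|S((0,j),e')\|_p$. This norm is invariant under
transposition and $[SS']_p\le[S]_{2p}[S']_{2p}$. We first need a small gain at low
momentum.

\begin{lemma}\label{small}
There is $\alpha>0$ such that $[\chi_{L/2}W\chi_{L/2}]_p\le C_pL^{-\alpha}$ for all
$p$.
\end{lemma}

An entry of $\chi_{L/2}T\chi_{L/2}$ has the form $\phi_1^tT\phi_2$, with
$\|\phi_1\|_{\ell^r}\le CL^{-d+d/r}$ and $\|\phi_2\|_{\ell^2}\le CL^{-d/2}$. By
(\ref{cut}) and (\ref{norm}) its difference at $e$ is at most
$C\|\phi_1\|_{\ell^r}|R\phi_2(e)|$. So (\ref{ES}) bounds its fluctuation in $L^p$ by
$CL^{-d-2\alpha}$, where $2\alpha=d/2-d/r$. We use this up to distance
$L^{1+\alpha/d}$ and (\ref{decay}) beyond. This proves the lemma.

Now take $\ell=L^\delta$, with $\delta<1$ and $L$ large. Split $K=K_1+B$ with
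$B=\chi_\ell K$. Then $K_1$ is a slice of range $\ell$, with associated operators
$R_1,T_1,W_1$.

We claim that $1+B\bar T_1$ has a bounded inverse. For deterministic $f$, the field
$v=T_1f$ satisfies $v=b(f-K_1v)$. Taking the mean square,
\[
\|\bar v\|^2+\E\|v-\bar v\|^2\le\theta^2\|f-K_1\bar v\|^2+\theta_1^2\,\E\|v-\bar v\|^2 .
\]
Hence $\|\bar v\|\le\theta\|f-K_1\bar v\|\le\theta\|f+B\bar v\|+\theta_1\|\bar v\|$.
It follows that $\|f\|\le C\|(1+B\bar T_1)f\|$, which for a matrix multiplier is
the claim.

The symbol of $\cB=(1+B\bar T_1)^{-1}B$ is supported in $|k|\le2/\ell$. By
(\ref{decay}) it obeys the second bound in (\ref{slice}), so $[\cB]_p\le C\log L$.
We have
\begin{align*}
1+Kb&=(1+B\bar T_1)(1+\cB W_1)(1+K_1b),\\
R&=R_1(1+\cB W_1)^{-1}(1-\cB\bar T_1).
\end{align*}
Expand the middle inverse to a fixed order $n$. A factor $W_1$ between two $\cB$'s
can be replaced by $\chi_{\ell/2}W_1\chi_{\ell/2}$, and (\ref{decay}) bounds the
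norms of $R_1,W_1,\bar T_1$ by $C\ell^d$. So the explicit terms have norm at most
$C\ell^{3d}\log^nL$. The remainder is $R(1+B\bar T_1)Z$, where
\[
Z=(-\cB W_1)^n(1-\cB\bar T_1),\qquad
[Z]_p\le C\ell^{2d-(n-1)\alpha}\log^{n+1}L\le CL^{-2d}
\]
if $n$ is large in terms of $\delta$. By (\ref{norm}) an entry of the remainder is
at most $C$ times the $\ell^1$ norm of a column of $Z$, hence $O(L^{-2d})$ in $L^p$.
We sum these bounds up to distance $L^2$ and use (\ref{decay}) beyond. This gives
$[R]_p\le CL^{3d\delta}\log^nL$, and $\delta$ is arbitrary. \qed

\medskip
The correctors follow at once. From now on an index $\ell$ refers to the slice
$\Pi_\ell$. Identify $v\in\R^d$ with the constant edge function $(x,j)\mapsto v_j$.
For $\ell\le\ell'\le2\ell$ the operator $B=\Pi_{\ell'}-\Pi_\ell$ kills constants, so
\[
(R_{\ell'}-R_\ell)v=-R_{\ell'}BT_\ell v=-R_{\ell'}B\chi_{\ell/2}W_\ell\chi_{\ell/2}v .
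\]
Therefore there are random vectors $\cE_e\in\R^d$ with all moments, and a matrix
$a_{\rm hom}$, such that
\begin{equation}\label{corr}
\|(R_\ell v)(e)-v\cdot\cE_e\|_p\le C\ell^{-\alpha/2}|v|,\qquad
|1+\hat{\bar T}_\ell(0)-a_{\rm hom}|\le C\ell^{-\alpha/2}.
\end{equation}
The field $R_\ell v=v-\Pi_\ell T_\ell v$ is stationary and curl free with mean $v$,
and $\nabla^*aR_\ell v=\nabla^*\chi_\ell T_\ell v$ tends to zero. So $\cE$ is the
gradient of the harmonic coordinates, and $a_{\rm hom}$ is the usual homogenized
matrix, which is symmetric and positive definite.

We can now define the dispersion law and the cross section:
\begin{align}
\omega(q)&=(q\cdot a_{\rm hom}q)^{1/2},\nonumber\\
\xi_e&=\E\big[(a_e-a'_e)\,\cE_e(a^e)\otimes\cE_e(a)\,\big|\,\mathcal F_e\big],\qquad
Q(q,q')=\sum_{j=1}^d\E\big[(q\cdot\xi_{(0,j)}q')^2\big],\nonumber\\
\sigma(q,dq')&=\frac{\pi\,Q(q,q')}{2\omega(q)^2}\,
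\delta\big(\omega(q')-\omega(q)\big)\frac{dq'}{(2\pi)^d},\qquad
\sigma(q)=\int\sigma(q,dq').\label{cross}
\end{align}
Tensors of the type of $Q$ are known to describe static fluctuations
\cite{BSW,MoO}.

The total rate $\sigma(q)$ is homogeneous of degree $d+1$. Let us check that it is
positive. By (\ref{cut}),
\begin{equation}\label{row}
R(a^e)(e,\cdot)=r_eR(e,\cdot),\qquad r_e=1+(a_e-a'_e)(R(a^e)K)(e,e).
\end{equation}
Here $|r_e|\le C$, and exchanging $a_e$ and $a'_e$ gives $|r_e|\ge1/C$. For the
slice $\Pi_\ell$ the number $r_e$ is real, hence positive by continuity in $a'_e$.
Letting $\ell\to\infty$ we find that $\xi_e$ is symmetric and that, for $e=(0,j)$,
\[
\E[a_e\,q\cdot\xi_eq]=\tfrac12\E\big[(a_e-a'_e)^2(q\cdot\cE_e(a^e))(q\cdot\cE_e)\big]
\ge c\,{\rm Var}(a_e)\,q_j^2 .
\]
So $Q(q,q)>0$ for $q\ne0$, and $c|q|^{d+1}\le\sigma(q)\le C|q|^{d+1}$.

\section{The vertex at the scale of the wave}

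We take the wavelength as unit of length, and set
\[
\nu=\eps^d,\qquad h=\eps^{-2}H .
\]
Sites are now labelled by $\eps\Z^d$, and $\int dx$ means $\nu\sum_x$. Kernels
$S(x,y)$ refer to this measure. The symbol $S(q)$ of a convolution operator is its
eigenvalue on $e^{iq\cdot x}$, so that $k=\eps q$. We write $F\prec\Theta$, or
$F=O_\prec(\Theta)$, if $\|F\|_p\le C_{p,\delta}\eps^{-\delta}\Theta$ for all $p$
and $\delta>0$, uniformly in the free variables. This relation is stable under
products and under maxima over $\eps^{-C}$ terms. Throughout, $\eps$ is small.

Fix a compact interval $I\subset(0,\infty)$ and put $m=\max I+3$. Let $D$ be the
multiplier $D(q)=\sqrt m\,\chi(q/\rho)$, where $\rho$ is a large constant. For
$|z|\le m-1$ we define the \emph{vertex}
\begin{equation}\label{vertex}
A=D\,\frac1{h+D^2-z}\,D,\qquad V=A-\bar A .
\end{equation}
The term $D^2$ gives a mass to the propagating modes, so that $A$ is built on a
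slice. Indeed let $\tilde q_j=(e^{i\eps q_j}-1)/(i\eps)$, let $G_0$ be the
multiplier $(|\tilde q|^2+D^2-z)^{-1}$, and put
\[
K=\eps^{-2}\nabla G_0\nabla^*,\qquad U=\eps^{-1}\nabla G_0D .
\]
The symbol $\tilde q\tilde q^*G_0(q)$ of $K$ has norm at most $1$ for $|q|\le\rho$,
and at most $1+Cm/\rho^2$ elsewhere. For $\rho$ large $K$ is thus a slice of range
$1/\eps$. With its operators $R$ and $T$,
\[
A=DG_0D-U^tTU .
\]
We also take $\rho$ so large that $\omega(q)^2\ge2m$ for $|q|\ge\rho/2$.

Define $\psi_e$ by $(RUf)(e)=\int\psi_e(y)f(y)dy$. By (\ref{cut}) and (\ref{row}),
\begin{equation}\label{rankone}
\Delta_eA(x,y)=\nu(a_e-a'_e)\,\psi_e(x;a^e)\psi_e(y)=\nu t_e\,\psi_e(x)\psi_e(y),
\end{equation}
where $t_e=(a_e-a'_e)r_e$ is bounded. Put $u(q)=D(q)/(\omega(q)^2+D(q)^2-z)$.

\begin{lemma}\label{twoscale}
We have $\psi_e(y)\prec\br{x_e-y}^{-N}$ and
\begin{align}
\int\psi_e(y)e^{iq\cdot(y-x_e)}dy&=iu(q)\,q\cdot\cE_e+O_\prec(\eps^c),\label{psi}\\
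\bar A(q)&=D(q)u(q)+O(\eps^c).\label{Abar}
\end{align}
For $|z|\le m-2$, (\ref{Abar}) may be differentiated any fixed number of times in
$q$ and $z$.
\end{lemma}

\prf The first bound follows from Theorem \ref{annealed}, since $U$ has a smooth
compactly supported symbol. For the others we may assume $|q|\le2\rho$.

Take $\ell=\eps^{-1/2}$ and write $K=\Pi_\ell+B+B'$ with $B=\chi_\ell K$. Then
$B'=zG_0\Pi_\ell$, and dyadic decomposition gives $[B']_p\le C(\eps\ell)^2$. Let
$f=Ue^{iq\cdot x}$. By (\ref{decay}) and (\ref{corr}), the plane wave $f'$ which
solves $(1+B\bar T_\ell)f'=f$ is
\[
f'=\frac{i\tilde q\,D(q)\,e^{iq\cdot x}}
{\tilde q^*\big(1+\hat{\bar T}_\ell(\eps q)\big)\tilde q+D(q)^2-z}
=\big(iu(q)q+O(\eps^c)\big)e^{iq\cdot x}.
\]
Now
\[
(1+Kb)R_\ell f'=f+B\chi_{\ell/2}W_\ell\chi_{\ell/2}f'+B'T_\ell f' .
\]
Applying $R$, Theorem \ref{annealed} and Lemma \ref{small} give
$Rf=R_\ell f'+O_\prec(\eps^c)$ at every edge. Freezing the phase of $f'$ over the
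range of $R_\ell$ costs $O_\prec(\eps\ell)$, and (\ref{corr}) gives (\ref{psi}).

Averaging $bRf$ and applying $U^t$ we get
\[
\bar A(q)=\frac{D}{|q|^2+D^2-z}\big(D-(\omega^2-|q|^2)u\big)+O(\eps^c),
\]
which is (\ref{Abar}). All derivatives of $\bar A$ are bounded, by (\ref{decay})
and analyticity in $z$. The last assertion follows by interpolation, with a smaller
$c$. \qed

\medskip
We now evaluate a tree line. Call a random operator $Z$ \emph{local of size}
$\zeta$ if $Z(x,y)\prec\zeta\br{x-y}^{-N}$. Then $\E\|Z^*f\|^2\prec\zeta^2\|f\|^2$
for deterministic $f$, by the inequalities of Minkowski and Young. Hence, if $M$ is
any random operator,
\begin{equation}\label{local}
\|\E[ZM]\|\prec\zeta\,\sup_a\|M\| .
\end{equation}

\begin{lemma}\label{oneline}
Let $A_1,A_2\in\{A,A^*\}$ and $V_i=A_i-\bar A_i$. Let $Y=Y(a)$ have a kernel with
$Y(x,y)\prec\Theta$ and $Y(x,y)-\bar Y(x,y)\prec\Lambda$, where $\Theta\ge1$, or let
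$Y$ be the identity plus such an operator. Let $\gamma_e=1+O_\prec(\nu^{1/4})$ be
random numbers. Then
\[
-\sum_e\E'[\gamma_e\,d_eA_1\,Y\,\Delta_eA_2]=\E[V_1\bar YV_2]+Z .
\]
The first term is local of size $\nu\Theta$, and $Z$ is local of size
$\nu(\Lambda+\nu^{1/4}\Theta)$.
\end{lemma}

\prf Both $d_eA_i(x,y)$ and $\Delta_eA_i(x,y)$ are
$O_\prec(\nu\br{x-x_e}^{-N}\br{y-x_e}^{-N})$, and there are $d/\nu$ edges per unit
volume. So we may replace $\gamma_e$ by $1$ and $Y$ by $\bar Y$ within the stated
error. What remains is the contraction of $\bar Y$ with
\[
S(x_1,\dots,x_4)=-\sum_ed_eA_1(x_1,x_2)\,\E'\Delta_eA_2(x_3,x_4)
\prec\nu\,\br{{\rm diam}\{x_i\}}^{-N}.
\]
By (\ref{line}), $\bar S$ produces $\E[V_1\bar YV_2]$.

It remains to bound $S-\bar S$. Both factors in the term $e$ are conditional
expectations of (\ref{rankone}) or of its conjugate. Resample a spring $e'\ne e$.
By (\ref{cut}) this changes $\psi_e$ and $t_e$ by $O_\prec(1)$ times an entry
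$(RK)(e,e')$, taken in a configuration with the law of $a$. Thus
\[
\|\Delta_{e'}S\|_p\prec\nu^2\sum_e\big(1_{e=e'}+\|(RK)(e,e')\|_{4p}\big)
\sum_{i=1}^4\br{x_e-x_i}^{-N}.
\]
By Theorem \ref{annealed} the matrix in parentheses has row and column sums
$\prec1$. Hence $\sum_{e'}\|\Delta_{e'}S\|_p^2\prec\nu^3$, and (\ref{ES}) gives
$S-\bar S\prec\nu^{3/2}$. The geometric mean of this bound and the previous one is
$\nu^{5/4}\br{{\rm diam}\{x_i\}}^{-N/2}$. \qed

\medskip
The main term can be computed. Let $z=E+i\eta$ with $E\in I$ and $\eta=O(\nu)$. From
now on $u$ is evaluated at $z=E$, so it is real. By (\ref{rankone}) and (\ref{psi}),
\[
\iint e^{-iq'\cdot x}d_eA_i(x,y)e^{iq\cdot y}dxdy
=-\nu e^{i(q-q')\cdot x_e}\big(u(q)u(q')\,q\cdot\xi_eq'+O_\prec(\eps^c)\big).
\]
Fix $\kappa\in\R^d$, possibly zero. Suppose that $\bar Y$ is a multiplier
$\bar Y(q)$ followed by multiplication by $e^{i\nu\kappa\cdot x}$. By stationarity
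$\E[V_1\bar YV_2]=\sum_e\E[d_eA_1\bar Yd_eA_2]$ has the same form. The sum over
$x_e$ gives a factor $1/\nu$, and the multiplier is
\begin{equation}\label{golden}
\nu\int_{|q'|\le2\rho}\big(u(q)^2u(q')^2Q(q,q')+O(\eps^c)\big)\bar Y(q')\,
\frac{dq'}{(2\pi)^d}.
\end{equation}

\section{The mean wave and its decay}\label{mean}

If $\mathsf y$ solves the wave equation, then $f=\sqrt H\,\mathsf y+i\dot{\mathsf y}$
evolves by $e^{-it\sqrt H}$, and $\|f\|^2$ is twice the energy. We look at times
$t=\eps^{-d-1}\tau$ and put
\[
\cU_\tau=e^{-it\sqrt H}=e^{-i\tau\sqrt h/\nu}.
\]
The symbol $\bar{\cU}_\tau(q)$ is the mean amplitude at time $t$ of the plane wave
of lattice momentum $\eps q$.

\begin{theorem}[Rayleigh's law]\label{rayleigh}
Let $d\ge2$ and $\theta<1$. There are real frequencies
$\Omega_\eps(q)=\omega(q)+o(1)$ such that, as $\eps\to0$,
\[
\bar{\cU}_\tau(q)=e^{-i\tau\Omega_\eps(q)/\nu}\,e^{-\sigma(q)\tau/2}+o(1),
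\]
uniformly for $q$ in compact subsets of $\R^d\setminus\{0\}$ and $\tau$ in compact
subsets of $[0,\infty)$. The rate $\sigma(q)\asymp|q|^{d+1}$ is given by
(\ref{cross}).
\end{theorem}

The proof occupies this section. Let $z=E+i\eta$ with $E\in I$ and
$\nu^2\le\eta\le1$, and put
\[
g=D(h-z)^{-1}D,\qquad X=1+g=(1-A)^{-1}.
\]
The last equality is the resolvent identity, in Birman--Schwinger form. These
operators are symmetric, $\|X\|\le C/\eta$, and we have the Ward bound
\begin{equation}\label{ward}
\int|g(x,y)|^2dy\le m\,\eta^{-1}\,\im g(x,x).
\end{equation}
By the Combes--Thomas estimate and (\ref{decay}), the kernels in this section and
the next are deterministically bounded by $C_N\eps^{-C}\br{\eps^C(x-y)}^{-N}$. So in
any sum or supremum with one point fixed only polynomially many points matter, up
to an error smaller than any power of $\eps$. We use this without further comment.

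We begin with the two relations on which everything rests. Put
$\Sigma=\E[V\bar XV]$.

\begin{lemma}\label{master}
Suppose that $g(x,y)\prec\Theta$, with $1\le\Theta\le\nu^{-1/2}$.
\begin{itemize}
\item[(i)] If $g(x,y)-\bar g(x,y)\prec\Lambda$, then $\|\Sigma\|\prec\nu\Theta$ and
\[
\|(1-\bar A-\Sigma)\bar X-1\|\prec\nu\eta^{-1}(\Lambda+\nu^{1/4}\Theta).
\]
\item[(ii)] If $\int|g(x,y)|^4dy\prec\mathcal N$, then
$g(x,y)-\bar g(x,y)\prec\nu^{1/2}(1+\mathcal N)^{1/2}$.
\end{itemize}
\end{lemma}

\prf Since $\Delta_eA$ has rank one,
\begin{equation}\label{DX}
\Delta_eX=\gamma_e\,X\,\Delta_eA\,X,\qquad
\gamma_e=1+\nu t_e\int\psi_e\,X(a^e)\psi_e=1+O_\prec(\nu\Theta).
\end{equation}
Averaging $(1-A)X=1$ and using (\ref{line}) gives
\[
(1-\bar A)\bar X=1+\E[VX]=1-\sum_e\E[\gamma_e\,d_eA\,X\,\Delta_eA\,X].
\]
Lemma \ref{oneline} and (\ref{local}) prove (i).

For (ii), (\ref{DX}) gives
$|\Delta_eg(x,y)|\le C\nu|\gamma_e|\,|X\psi_e(x)|\,|X\psi_e(y)|$. Over the relevant
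edges we have $\max|\gamma_e|\prec1$ and $\max\br{x_e-y}^N|\psi_e(y)|\prec1$. Young's
inequality then gives
\begin{equation}\label{young}
\nu\sum_e|X\psi_e(x)|^4\prec1+\mathcal N .
\end{equation}
By the Schwarz inequality $\sum_e|\Delta_eg(x,y)|^2\prec\nu(1+\mathcal N)$, and we
conclude by (\ref{ES}). \qed

\medskip
Next we describe the energy shell. Let $n(q)=1-\bar A(q)$, evaluated at $z=E$. It is
real. By Lemma \ref{twoscale} it is within $O(\eps^c)$, together with any fixed
number of derivatives, of
\[
n_0(q)=\frac{\omega(q)^2-E}{\omega(q)^2+D(q)^2-E}.
\]
At $z=E+i\eta$ we have $1-\bar A=n+O(\eta)$. Moreover (\ref{vertex}) gives
$\im A\ge\eta A^*A/m$, hence $\im\bar A(q)\ge\eta|\bar A(q)|^2/m$. Therefore
\begin{equation}\label{lower}
|1-\bar A(q)|\ge c\,(|n(q)|+\eta).
\end{equation}

Let $\cM$ be the multiplier $\chi(q/2\rho)(n^2+\eta^2)^{-1/2}$. Near $n=0$ the level
sets of $n$ are smoothly close to ellipsoids. The Fourier transform of a smooth
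density on such a surface is $O(\br x^{-(d-1)/2})$ \cite[Chapter VIII]{St}. By the
coarea formula,
\begin{equation}\label{M}
\cM(x,0)\prec\br x^{-(d-1)/2},\quad
\int|\cM(x,0)|^2dx\le\frac C\eta,\quad
\int|\cM(x,0)|^4dx\prec1 .
\end{equation}
The third bound follows from the first two by splitting at $|x|=1/\eta$. It is
through (\ref{M}) that we use $d\ge2$.

We first treat times slightly shorter than the kinetic one.

\begin{lemma}\label{sub}
Fix $0<\delta<1$. For $\nu^{1-\delta}\le\eta\le1$ we have $|\bar g(q)|\le C\cM(q)$ and
$g(x,y)-\bar g(x,y)\prec\nu^{1/2}$. In particular $g(x,y)\prec1$.
\end{lemma}

\prf Let $P=D|h-z|^{-1}D$, and write $g_\eta$ to display the dependence on $\eta$.
For $\eta\le\eta_0\le1$ the spectral theorem gives
\begin{equation}\label{mono}
|g(x,y)|^2\le P(x,x)P(y,y),\qquad
P\le C\frac{\eta_0}\eta\Big(D^2+\sum_{j\ge0:\,2^j\eta_0\le1}\im g_{2^j\eta_0}\Big).
\end{equation}
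The bound $g(x,y)\prec1$ is trivial at $\eta=1$. Suppose that it holds on
$[\eta_0,1]$, and let $\max(\eta_0\nu^{\delta/2},\nu^{1-\delta})\le\eta\le\eta_0$.

By (\ref{mono}), $g(x,y)\prec\Theta:=\nu^{-\delta/2}$, and
$\nu\Theta/\eta\le\nu^{\delta/2}$. Lemma \ref{master}(i) with $\Lambda=\Theta$ gives
$(1-\bar A)\bar X=1+o(1)$. Since $\bar g(q)$ vanishes for $|q|\ge2\rho$,
(\ref{lower}) gives $|\bar g(q)|\le C\cM(q)$.

The fourth power of the $L^4$ norm of a kernel is, up to a constant, the squared
$L^2$ norm of the self-convolution of its symbol. So (\ref{M}) implies
$\int|\bar g(x,y)|^4dy\prec1$. If $g-\bar g\prec\Lambda$, then by (\ref{ward})
\[
\int|g|^4dy\le C\int|\bar g|^4dy+C\sup_y|g-\bar g|^2\int|g-\bar g|^2dy
\prec1+\Lambda^2\Theta/\eta .
\]
Lemma \ref{master}(ii) therefore improves $\Lambda$ to
$\nu^{1/2}+\nu^{\delta/4}\Lambda$. This is the closed inequality we were after.
Starting from $\Lambda=\Theta$, a bounded number of iterations gives
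$\Lambda=\nu^{1/2}$. Hence the lemma holds at $\eta$. A bounded number of such steps
reaches $\nu^{1-\delta}$. \qed

\medskip
From now on $\eta/\nu$ stays in a compact subset of $(0,\infty)$. The inequality
just used no longer contracts, but positivity supplies the missing gain. Put
$\beta=1/(8d)$.

\begin{lemma}\label{kin}
We have $P(x,x)\prec1$, $g(x,y)\prec1$, and
\[
\int|g(x,y)|^4dy\prec\nu^{-1+2\beta},\qquad g(x,y)-\bar g(x,y)\prec\nu^\beta .
\]
\end{lemma}

\prf Apply (\ref{mono}) with $\eta_0=\nu^{1-\delta}$. Since $\delta$ is arbitrary,
the factor $\eta_0/\eta$ is absorbed by $\prec$. This gives the first two bounds.

Let $v=\nu^{-1/2}$. Let $S$ be the random set of the $\lceil v/\nu\rceil$ sites $y$
where $|g(x,y)|$ is largest, so that its measure lies between $v$ and $2v$. For each
term of (\ref{mono}), Lemma \ref{sub} gives $\im\bar g\le C\cM$ as operators, and
says that $g-\bar g$ has entries $O_\prec(\nu^{1/2})$. Schur's test and (\ref{M})
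give, whatever the shape of $S$,
\[
\|1_SP1_S\|\prec v^{1-1/(2d)}+v\nu^{1/2}+1\le3v^{1-1/(2d)} .
\]
By the polar decomposition of $(h-z)^{-1}$,
\[
\int_S|g(x,y)|^2dy\le\|1_SP1_S\|\,P(x,x)\prec v^{1-1/(2d)} .
\]
Outside $S$ we therefore have $\sup_y|g(x,y)|^2\prec v^{-1/(2d)}=\nu^{2\beta}$. With
(\ref{ward}) this gives $\int|g|^4dy\prec v+\nu^{2\beta-1}$. Lemma \ref{master}(ii)
gives the last bound. \qed

\medskip
We can now solve for the mean. Define $w(q)$ by $1-\bar A-\Sigma=n-\nu w$.

\begin{lemma}\label{dyson}
We have $\bar X(q)=(1+O(\eps^c))/(n(q)-\nu w(q))$ and $w=w_0+O(\eps^c)$, where
\[
w_0(q)=u(q)^2\Big(\frac{i\eta}\nu
+\int\frac{u(q')^2Q(q,q')}{n_0(q')-i0}\frac{dq'}{(2\pi)^d}\Big).
\]
\end{lemma}

\prf The first formula follows from Lemmas \ref{master}(i) and \ref{kin}. Since
$|\bar g(q)|\le\bar P(q)$ and $\bar P(0,0)\prec1$, we have
$\int_{|q|\le2\rho}|\bar X(q)|dq\prec1$. Using (\ref{golden}) and
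$\partial_z(Du)=u^2$ we get $w=w_1+O(\eps^c)$, with
\[
w_1(q)=u(q)^2\Big(\frac{i\eta}\nu+\int u(q')^2Q(q,q')\bar X(q')\frac{dq'}{(2\pi)^d}\Big).
\]
This function and its gradient are $\prec1$. Near the shell $\im w_1\ge c$, because
$\im\bar X\ge0$. Hence $|n-\nu w_1|^{-1}\prec(|n|+\nu)^{-1}$, and in the last
integral we may replace $\bar X$ by $(n-\nu w_1)^{-1}$ at the cost $O(\eps^c)$.

Near the shell use $n$ and the direction of $q'$ as coordinates. In the layer
$|n|\le\nu^{1/2}$ freeze the numerator, the Jacobian and $w_1$ at $n=0$. The
integral of $(n-\nu w_1)^{-1}$ across the layer is then $i\pi+O_\prec(\nu^{1/2})$.
Outside the layer replace $(n-\nu w_1)^{-1}$ by $1/n$. All errors are
$O_\prec(\nu^{1/2})$, so we have replaced $\bar X$ by $(n-i0)^{-1}$. Finally $n$ is
$O(\eps^c)$ close to $n_0$ in $C^2$. \qed

\medskip
On the shell $\omega(q)^2=E$ we have $u^2=1/m$ and
$\nabla n_0=2\omega\nabla\omega/m$. Comparing with (\ref{cross}),
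\begin{equation}\label{onshell}
m\,w_0(q)=i\eta/\nu+\Gamma(q)+i\omega(q)\sigma(q),
\end{equation}
where $\Gamma$ is real and continuous.

We finish the proof of Theorem \ref{rayleigh}. For a polynomial $\phi$, the symbol
of $\E\phi(h)$ is continuous in $q$ and is a positive functional of $\phi$. So there
are probability measures $\mu_q$ such that this symbol is $\int\phi\,d\mu_q$ for
every continuous $\phi$. Choose $I$ to contain the relevant values of $\omega(q)^2$
in its interior. By Lemma \ref{twoscale} the equation $n(q)=0$ has a solution
$E=E_\eps(q)=\omega(q)^2+O(\eps^c)$, which is uniformly Lipschitz in $q$.

Take $z=E_\eps(q)+\nu\zeta$ with $\im\zeta>0$. Then
$n(q)=-\nu({\rm Re}\,\zeta/m+o(1))$, and Lemma \ref{dyson} gives
\[
\nu\int\frac{d\mu_q(E')}{E'-z}=\frac\nu m\big(\bar X(q)-1\big)
\longrightarrow\frac{-1}{\zeta+\Gamma(q)+i\omega(q)\sigma(q)} .
\]
The limit is the Stieltjes transform of the Cauchy law with center $-\Gamma$ and
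half width $\omega\sigma$. So the law of $(E'-E_\eps)/\nu$ under $\mu_q$ converges
weakly to that law. Consequently the law of $(\sqrt{E'}-\Omega_\eps)/\nu$, with
\begin{equation}\label{Omega}
\Omega_\eps=\sqrt{E_\eps}-\nu\Gamma/(2\omega),
\end{equation}
converges to the centered Cauchy law of half width $\sigma/2$. Its characteristic
function converges locally uniformly. The argument applies along any convergent
sequence of momenta, which gives the uniformity in $q$. \qed

\section{Transport of the energy}\label{energy}

The energy lost by the mean wave goes into incoherent waves. We follow it in phase
space, with macroscopic position $\mathsf x=\nu x$, which is $\eps^{d+1}$ times the
original lattice position. For $\kappa\in\R^d$ and a multiplier
$\varphi\in C_c^\infty(\R^d\setminus\{0\})$ put
\[
O=e^{i\nu\kappa\cdot x}\,\varphi .
\]
The numbers $(f,Of)$ test the Wigner distribution of $f$ against
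$e^{i\kappa\cdot\mathsf x}\varphi(q)$.

\begin{theorem}[Radiative transfer]\label{transfer}
Let $d\ge2$ and $\theta<1$. Let $f_\eps$ be deterministic unit vectors whose Fourier
transforms, in the variable $q$, are supported in a fixed compact subset of
$\R^d\setminus\{0\}$. Suppose that there is a probability measure $\cW_0$ such that
$(f_\eps,Of_\eps)\to\int e^{i\kappa\cdot\mathsf x}\varphi(q)\,d\cW_0$ for all
$\kappa,\varphi$. Then for all $\kappa,\varphi$, locally uniformly in $\tau\ge0$,
\[
\lim_{\eps\to0}\E\,(\cU_\tau f_\eps,O\,\cU_\tau f_\eps)
=\int e^{i\kappa\cdot\mathsf x}\varphi(q)\,d\cW_\tau .
\]
Here $\cW_\tau$ is the law at time $\tau$ of the Markov process which starts from
$\cW_0$, moves with velocity $\nabla\omega(q)$ and changes momentum at the rates
(\ref{cross}). In other words, in the weak sense,
\[
\partial_\tau\cW+\nabla\omega(q)\cdot\nabla_{\mathsf x}\cW
=\int\sigma(q,dq')\big(\cW(\mathsf x,q')-\cW(\mathsf x,q)\big).
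\]
\end{theorem}

\prf We compute Laplace transforms in $\tau$. Fix $s>0$ and put
$\lambda(q)=s+\sigma(q)-i\kappa\cdot\nabla\omega(q)$. The transform of the right
hand side is $\int e^{i\kappa\cdot\mathsf x}\Psi(q)\,d\cW_0$, where
\begin{equation}\label{Psi}
\lambda(q)\Psi(q)=\varphi(q)+\int\sigma(q,dq')\Psi(q').
\end{equation}
Since $|\lambda|\ge s+\sigma$, this equation is a contraction in the supremum norm
on any compact union of shells. Its solution is continuous with compact support.

Let $J\subset(0,\infty)$ be a compact interval whose interior contains the values of
$\omega$ on the supports of $\varphi$ and $\hat f_\eps$. Let $I$ contain a
neighborhood of $\{\varpi^2:\varpi\in J\}$. For $\varpi\in J$ take
$z=(\varpi+i\nu s/2)^2$, so that $\eta=\nu s\varpi$. We join the resolvent to its
mirror image:
\[
Y=X^*OX,\qquad F=O+\E[V^*\bar YV].
\]
Both $\bar Y$ and $F$ are multipliers followed by $e^{i\nu\kappa\cdot x}$. We denote
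the multipliers by $\bar Y(q)$ and $F(q)$.

\begin{lemma}\label{ladder}
We have $F(q)\prec1$ and
\begin{equation}\label{BS}
\nu\bar Y(q)=\frac{\nu F(q)}{(n-\nu w)^*(q+\nu\kappa)\,(n-\nu w)(q)}
+O\Big(\frac{\eps^c}{|n(q)|+\nu}\Big).
\end{equation}
\end{lemma}

Indeed $\|Y\|\le C\nu^{-2}$. By (\ref{ward}) and Lemma \ref{kin} we have
$Y(x,y)\prec\nu^{-1}$, and the rows and columns of $Y$ have squared $L^2$ norm
$\prec\nu^{-3}$. Their fourth powers thus have integral $\prec\nu^{-5}$. By
(\ref{DX}),
\begin{equation}\label{DY}
\Delta_eY=\gamma_e^*X^*\Delta_eA^*\,Y+\gamma_eY\Delta_eA\,X
+|\gamma_e|^2X^*\Delta_eA^*\,Y\Delta_eA\,X .
\end{equation}
We estimate the sum of squares as in Lemma \ref{master}(ii), using (\ref{young})
with $\mathcal N=\nu^{-1+2\beta}$ and its analog for $Y$. The first two terms
contribute $O_\prec(\nu\,\mathcal N^{1/2}\nu^{-5/2})$, and the third
$O_\prec(\nu\,\mathcal N)$. By (\ref{ES}),
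\[
Y(x,y)-\bar Y(x,y)\prec\nu^{-1+\beta/2}.
\]

Now average $(1-A^*)Y=OX$ and use (\ref{line}):
\[
(1-\bar A^*)\bar Y=O\bar X-\sum_e\E[d_eA^*\,\Delta_eY].
\]
Insert (\ref{DY}). We treat the three terms with Lemma \ref{oneline} and
(\ref{local}).
\begin{itemize}
\item In the first the tree line encloses $X^*$. It gives $\Sigma^*\bar Y$, with an
error $\prec\nu^{1+\beta}\nu^{-2}$ in norm.
\item In the second it encloses $Y$. It gives $\E[V^*\bar YV]\bar X$, whose first
factor is local of size $1$, with an error $\prec\nu^{\beta/2}\nu^{-1}$.
\item The third is $\E[ZX]$, with $Z$ local of size $\nu$. Indeed three differences
of $A$ give $\nu^3$, while $Y$ and the sum over $e$ give $\nu^{-1}$ each.
\end{itemize}
Hence $F(q)\prec1$ and $(1-\bar A-\Sigma)^*\bar Y=F\bar X+O(\eps^c/\nu)$. Lemma
\ref{dyson}, which implies $|n-\nu w|\ge c(|n|+\nu)$, now gives (\ref{BS}). This
proves the lemma.

By (\ref{BS}), $\int_{|q|\le2\rho}\nu|\bar Y|dq\prec1$. So (\ref{golden}) gives
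\begin{equation}\label{Feq}
F(q)=\varphi(q)+\int u(q)^2u(q')^2Q(q,q')\,\nu\bar Y(q')\frac{dq'}{(2\pi)^d}+O(\eps^c).
\end{equation}
In particular $F$ is within $O(\eps^c)$ of a function with Lipschitz constant
$\prec1$. Insert (\ref{BS}) into (\ref{Feq}). The error term and the region
$|n|>\nu^{1/2}$ contribute $O(\eps^c)$. In the remaining layer we freeze $F$, $w$,
$\nabla n$ and the smooth factors on the shell, at the same cost. By residues and
(\ref{onshell}),
\begin{equation}\label{residue}
\int_\R\frac{\nu\,dn}{(n+\nu\kappa\cdot\nabla n_0-\nu w_0^*)(n-\nu w_0)}
=\frac{2\pi}{2\,\im w_0-i\kappa\cdot\nabla n_0}=\frac{\pi m}{\varpi\lambda}.
\end{equation}
Moreover $\delta(n_0)=(m/2\varpi)\,\delta(\omega-\varpi)$ and $u^2=1/m$ on the
shell, up to the negligible difference between $E$ and $\varpi^2$. So for
$\omega(q)=\varpi$, equation (\ref{Feq}) becomes
\[
F(q)=\varphi(q)+\int\sigma(q,dq')\frac{F(q')}{\lambda(q')}+O(\eps^c).
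\]
By the contraction property of (\ref{Psi}), $F=\lambda\Psi+O(\eps^c)$ on the shell.

We now fix $q$ in the support of $\hat f_\eps$ and integrate (\ref{BS}) over
$\varpi$ instead. Near the shell $\partial_\varpi n=-2\varpi/m+o(1)$. So
(\ref{residue}) gives, uniformly in $q$,
\begin{equation}\label{intY}
\frac1{2\pi}\int_J\frac{4\varpi^2}{m^2}\,\nu\bar Y(q)\,d\varpi=\Psi(q)+o(1).
\end{equation}

Let us return to the time variable. Write $f=f_\eps$,
$\Phi_\eps(\tau)=\E(\cU_\tau f,O\,\cU_\tau f)$ and
$\mathcal G=(\sqrt h-\varpi-i\nu s/2)^{-1}$. By Plancherel's formula,
\[
\int_0^\infty e^{-s\tau}\Phi_\eps(\tau)d\tau
=\frac\nu{2\pi}\int_\R\E(\mathcal Gf,O\mathcal Gf)\,d\varpi .
\]
The part $\varpi\notin J$ tends to zero, because we have seen that $\mu_q$
concentrates at $\omega(q)^2$. For $\varpi\in J$ we have
\[
\mathcal G=2\sqrt z\,(h-z)^{-1}+(\sqrt h+\sqrt z)^{-1},
\]
which differs from $2\varpi(h-z)^{-1}$ by a uniformly bounded operator. Also
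$Df=\sqrt mf$ and $DOD=mO$. Bounded terms, including the difference $X-g$,
contribute $O(\nu^{1/2})$, since $\int_J\|(h-z)^{-1}f\|^2d\varpi\le C/\nu$. We may
therefore replace $(\mathcal Gf,O\mathcal Gf)$ by $4\varpi^2m^{-2}(f,Yf)$. By
(\ref{intY}),
\[
\int_0^\infty e^{-s\tau}\Phi_\eps(\tau)d\tau=(f,e^{i\nu\kappa\cdot x}\Psi f)+o(1)
\longrightarrow\int e^{i\kappa\cdot\mathsf x}\Psi(q)\,d\cW_0 .
\]

It remains to prove equicontinuity. Let $\cU^0_\delta$ be the multiplier
$e^{-i\delta\Omega_\eps/\nu}$. Theorem \ref{rayleigh} gives, uniformly for
$0\le\delta\le1$,
\[
\E\|\cU_\delta f-\cU^0_\delta f\|^2
=2-2\,{\rm Re}\,(\cU^0_\delta f,\bar{\cU}_\delta f)\le C\delta+o(1).
\]
So in $\Phi_\eps(\tau+\delta)$ we may replace $\cU_\tau\cU_\delta f$ by
$\cU_\tau\cU^0_\delta f$, at the cost $C\delta^{1/2}+o(1)$. The bounded operator
$\E[\cU_\tau^*O\,\cU_\tau]$ shifts momenta by $\nu\kappa$, and
$\Omega_\eps(q+\nu\kappa)-\Omega_\eps(q)=O(\nu)$ by (\ref{Omega}). Removing
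$\cU^0_\delta$ therefore costs $O(\delta)$. Thus
\[
|\Phi_\eps(\tau+\delta)-\Phi_\eps(\tau)|\le C\delta^{1/2}+o(1).
\]
The functions $\Phi_\eps$ are uniformly bounded, so every sequence $\eps\to0$ has a
locally uniformly convergent subsequence. The Laplace transform identifies the
limit. \qed

\section{Further topics}

\subsection{The role of the contrast}

If one replaces $\cE_e$ by the unit vector along $e$, then $Q(q,q')$ becomes
${\rm Var}(a_e)\sum_jq_j^2q_j'^2$, and (\ref{cross}) becomes the Born approximation
for a weakly disordered crystal. The two theorems say that the golden rule remains
exact for long waves at any contrast, provided the bare spring is replaced by the
dressed scatterer $\xi_e$. The auxiliary parameters $m$ and $\rho$ have disappeared
from $\sigma$, as they must.

\subsection{Longer times}

We have proved nothing beyond bounded multiples of the mean free time. Lemma
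\ref{kin} gains a power of $\nu$, and we expect that this leaves room to reach a
short diffusive regime, as in \cite{BDH}. The existence of extended states at low
frequency for $d\ge3$ is a much harder question, on which the method says nothing.

\subsection{Other media}

Uniform ellipticity enters through (\ref{norm}), so percolation clusters are not
covered. On the other hand we used no maximum principle and no regularity of the
law of the springs. It is therefore natural to try the same vertex for elastic and
electromagnetic waves in the continuum. One would have to replace the rank one
identity (\ref{DX}) and to keep track of several polarizations. We have not carried
this out.

\end{document}
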